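\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage{float,algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\numberwithin{equation}{section}

\title{Worst-case hardness of synthetic data under differential privacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Generating differentially private synthetic data has been known to be computationally hard since 2009, but the known proofs assume one-way functions. We show that the worst-case assumption $\NP\not\subseteq\Ppoly$ suffices, and that it is also necessary. First, an efficient private synthesizer for a single CNF query on $d$-bit records yields polynomial-size circuits for satisfiability, whatever polynomial number of records it uses. Second, the same holds for two-way marginals with constant error and $n\le d^{\theta}$ records, for every $\theta<1$. About $\sqrt d$ records suffice for this task when computation is unrestricted. Third, the one-query result extends to arbitrary summaries that must evaluate the query however it is written as a circuit. Conversely, all three tasks have polynomial-size solutions if $\NP\subseteq\Ppoly$, with $\theta>1/2$ in the case of marginals. The proofs store a witness for a different formula in each record, and combine privacy with a tournament argument. For marginals with $n\ge d$ records, hardness from a worst-case assumption remains open.
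\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Synthetic data is among the most convenient ways to share a sensitive dataset. The curator publishes artificial records in the format of the real ones, and analysts apply their usual tools to them. The release is useful if it preserves the statistics of interest, such as the low-order marginals from which contingency tables and covariance matrices are computed.

\textit{Differential privacy} (DP) \citep{dwork2006calibrating} makes precise the requirement that such a release reveal little about any individual. Statistically, this requirement is mild. Private synthetic data can preserve exponentially many statistics at once \citep{blum2013learning,hardt2010multiplicative}. However, the general algorithms take time exponential in the dimension of a record. Practical methods avoid this cost by calling heuristic solvers for $\NP$-hard problems \citep{gaboardi2014dual,neel2019heuristics,vietri2020new}.

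To fix ideas, let $\bX=(\mathbf x_1,\dots,\mathbf x_n)$ be a dataset with rows in $\{0,1\}^d$. For a predicate $q:\{0,1\}^d\to\{0,1\}$, put $q(\bX)=n^{-1}\sum_i q(\mathbf x_i)$. Given a family $\cQ$ of predicates, the task is to privately output a dataset $\bY$ with
\begin{equation}\label{eq:task}
\max_{q\in\cQ}\,|q(\bY)-q(\bX)|\le\alpha .
\end{equation}
\citet{dwork2009complexity} proved that this task is intractable if one-way functions exist, and \citet{ullman2011pcps} extended the result to two-way marginals. In both proofs the records encode signed messages, so that a private synthesizer would have to forge a signature.

The existence of one-way functions is not known to follow from the worst-case hardness of $\NP$ \citep{impagliazzo1995personal,bogdanov2006worst}. The results above therefore leave a basic question open. \textit{Is private synthesis hard only when cryptography is possible, or is it as hard as $\NP$?} In particular, they do not show that a synthesizer must be able to solve the optimization problems that the practical methods hand to their solvers.

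The obvious reduction does not answer the question. Suppose that the query is a formula $\varphi$ and every record satisfies it. An accurate output then contains a satisfying assignment. But a reduction that wants to solve $\varphi$ has no such dataset to supply. Moreover, if $\varphi$ has few solutions, one of them occurs in many records and can be released privately. Without privacy the task is trivial, since $\bY=\bX$ satisfies \eqref{eq:task}.

We instead use $n$ different formulas $\Phi=(\varphi_1,\dots,\varphi_n)$ and the single query
\begin{equation}\label{eq:query}
\psi_\Phi(i,w):=\varphi_i(w).
\end{equation}
The $i$-th record is $(i,w_i)$, where $w_i$ satisfies $\varphi_i$. An accurate output solves some $\varphi_i$. By privacy, it still does so with noticeable probability after the $i$-th record is erased. Hence, \textit{among any $n$ satisfiable formulas, one can be solved from the solutions of the others}. We have no control over which one it is. A counting argument nevertheless shows that polynomially many solved formulas suffice to solve every satisfiable formula of the same size. These solved formulas are then built into a circuit.

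This gives a characterization of efficient private synthesis:
\begin{equation}\label{eq:equiv}
\text{polynomial-size private synthesizers exist}\quad\Longleftrightarrow\quad \NP\subseteq\Ppoly .
\end{equation}
We prove \eqref{eq:equiv} for one CNF query and any polynomial sample size above a constant. We also prove it for two-way marginals with $n=\lfloor d^{\theta}\rfloor$ records, where $1/2<\theta<1$, and for general summaries of one query. The result for marginals has a restricted range. It weakens the assumption of \citet{ullman2011pcps} to the weakest possible one for circuits, but it does not reach their sample sizes $n\ge d$.

\subsection{Related work and discussion}

Two lines of computational lower bounds for private query release go back to \citet{dwork2009complexity}; see \citet{vadhan2017complexity} for a survey. The first concerns synthetic data and uses signatures. Its strongest form is due to \citet{ullman2011pcps}, whose work is the closest to ours. We take from them the idea of storing a probabilistically checkable proof in each record, so that marginals can test its validity. The second line concerns arbitrary summaries and uses traitor tracing \citep{chor1994tracing}. It includes the results of \citet{ullman2013answering}, \citet{boneh2014multiparty} and \citet{kowalczyk2016strong}. Our result on summaries follows the usual hybrid argument for tracing, with hard-core bits of witnesses in place of encryption. All of these works rely on cryptographic assumptions. We know of no earlier lower bound for these tasks from $\NP\not\subseteq\Ppoly$.

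On the statistical side, two-way marginals at constant accuracy need about $\sqrt d$ records, up to logarithmic factors \citep{bun2014fingerprinting,hardt2010multiplicative}. Their numerical values can be released at this sample size in polynomial time \citep{dwork2015efficient}. Our lower bound for marginals thus separates answering these queries from realizing the answers by records. Tasks in which each record is itself a valid answer also appear in the recent information-theoretic lower bounds of \citet{stemmer2026refuting} and \citet{moran2026separating}. Erasing the record that the output points to is a standard step in such arguments.

The counting argument comes from structural complexity. \citet{ko1983self} used dominating sets in tournaments to show that selective languages have small circuits. Versions for larger tuples appear in \citet{amir2003some} and, in the study of instance compression, in \citet{fortnow2011infeasibility}. What is new here is the observation that differential privacy supplies the required tournament. In a similar spirit, \citet{blanc2025computational} base tradeoffs between time and sample size in non-private learning on $\NP$-hardness.

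\subsection{Organization}

Section~\ref{sec:prelim} fixes the model and collects the results from complexity theory that we use. Section~\ref{sec:main} presents the reduction and the three lower bounds. Section~\ref{sec:converse} states the converse, and Section~\ref{sec:conclusion} discusses what remains open. The theorems are proved in Appendix~\ref{app:proofs}, and two supporting lemmas in Appendix~\ref{app:lemmas}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$, and $\mathbf 1_{\{\cdot\}}$ for an indicator. For binary strings of equal length, $\langle r,w\rangle$ is the inner product modulo two, and $\operatorname{dist}(z,z')$ is the fraction of positions in which they differ. For any real function $g$ on records, $g(\bX)$ is its average over the rows of $\bX$. The dataset obtained from $\bX$ by replacing its $i$-th row with zeros is $\bX^{(i)}$. The length of the description of a formula $\psi$ is $|\psi|$.

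Let $\cF_s$ be the set of 3-CNF formulas with $2s$ clauses on the variables $w_1,\dots,w_s$. Repeated literals and clauses are allowed, so $|\cF_s|=(2s)^{6s}$. For a satisfiable $\varphi\in\cF_s$, let $w(\varphi)$ be its lexicographically first satisfying assignment. A 3-CNF formula with at most $s$ variables and at most $s$ clauses can be placed in $\cF_s$ without changing its number of solutions. To do so, force each unused variable to zero and repeat clauses as needed.

\subsection{Review on differential privacy}

Two datasets in $(\{0,1\}^d)^n$ are \textit{neighbors} if they agree outside one row.

\begin{definition}[Differential privacy, \citealp{dwork2006calibrating,dwork2006our}]
A mechanism $\cM$ is $(\varepsilon,\delta)$-DP if
\[
\PP\{\cM(\bX)\in E\}\le e^{\varepsilon}\,\PP\{\cM(\bX')\in E\}+\delta
\]
for all neighbors $\bX,\bX'$ and all sets $E$ of outputs. If $\cM$ also receives a public input, this is required for each value of that input.
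\end{definition}

\begin{definition}[Synthesizer]
An $\alpha$-accurate synthesizer for $\cQ$ outputs a nonempty dataset $\bY$ with rows in $\{0,1\}^d$. On every input $\bX$, it satisfies \eqref{eq:task} with probability at least $2/3$.
\end{definition}

A \textit{one-query synthesizer} receives a CNF formula $\psi$ as public input and takes $\cQ=\{\psi\}$. A \textit{marginal synthesizer} takes for $\cQ$ all conjunctions of one or two literals. The next definition drops the requirement that the output be a dataset.

\begin{definition}[Summary]\label{def:summary}
An $\alpha$-accurate one-query summarizer receives a CNF formula $\psi$ and a size bound $\sigma$, written in unary, as public inputs. It outputs a deterministic circuit $S$ that maps descriptions of circuits to numbers. On every input $\bX$, the following holds with probability at least $2/3$. For every circuit $q$ of size at most $\sigma$ that computes either $\psi$ or the constant $0$, we have $|S(q)-q(\bX)|\le\alpha$.
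\end{definition}

Only two functions are involved in Definition~\ref{def:summary}, but the summary must handle them however they are written. The output of a one-query synthesizer is such a summary, since one can evaluate $q$ on it.

We call a mechanism \textit{efficient} if, for all large $d$, it is computed by randomized circuits of size polynomial in the length of its input. This includes every polynomial-time algorithm.

\subsection{Preliminaries in complexity theory}

The inclusion $\NP\subseteq\Ppoly$ holds if and only if circuits of size $s^{O(1)}$ find a satisfying assignment for every satisfiable $\varphi\in\cF_s$. It would collapse the polynomial hierarchy \citep{karp1980some}. We use four published results.

\begin{lemma}[Assignment testers of quasi-linear size; \citealp{bensasson2008short}; Corollary~9.3 in \citealp{dinur2007pcp}]\label{lem:pcp}
There are constants $t\in\mathbb N$ and $\kappa,c>0$ with the following property. A polynomial-time algorithm maps any satisfiable circuit $C$ of size $m$, with input $z$, to a list of constraints on $z$ and auxiliary bits $y$. Each constraint reads at most $t$ bits. The numbers of constraints and of auxiliary bits are $O(m\log^c m)$. Moreover:
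\begin{enumerate}
\item[(1)] If $C(z)=1$, then some $y$ satisfies all constraints, and such a $y$ is computable from $(C,z)$ in polynomial time.
\item[(2)] Every pair $(z,y)$ violates at least a fraction $\kappa\cdot\min\{\operatorname{dist}(z,z'):C(z')=1\}$ of the constraints.
\end{enumerate}
\end{lemma}

Here the constant-size alphabet of \citet{dinur2007pcp} is written in binary. The string $y$ in (1) is the one built explicitly in the completeness proofs of these constructions.

\begin{lemma}[Good codes, \citealp{justesen1972class}]\label{lem:code}
There are a constant $\rho>0$ and polynomial-time maps $\mathrm{Enc}$ and $\mathrm{Dec}$ with the following property. The map $\mathrm{Enc}$ sends strings of length $k$ to strings of a common length $O(k)$, and $\mathrm{Dec}(z)=v$ whenever $\operatorname{dist}(z,\mathrm{Enc}(v))\le\rho$.
\end{lemma}

\begin{lemma}[Hard-core bits, \citealp{goldreich1989hard}]\label{lem:gl}
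Let $g$ be a randomized procedure and $w\in\{0,1\}^s$. Suppose that $g(r)=\langle r,w\rangle$ with probability at least $1/2+\eta$, over a uniform $r$ and the coins of $g$. Given $\eta$ and oracle access to $g$, an algorithm running in time $(s/\eta)^{O(1)}$ outputs a list that contains $w$ with probability at least $1/2$.
\end{lemma}

\begin{lemma}[Isolation, \citealp{valiant1986np}]\label{lem:vv}
If circuits of size $s^{O(1)}$ find the satisfying assignment of every $\varphi\in\cF_s$ that has exactly one, then $\NP\subseteq\Ppoly$.
\end{lemma}

\section{Hardness of private synthesis}\label{sec:main}

Our polynomial-time lower bounds hold in the following range of parameters.

\begin{assumption}[Sample size and privacy]\label{ass:range}
The quantities $n,\varepsilon,\delta$ are functions of $d$. For some constant $C$, they satisfy $2\le n\le d^{C}$, $\varepsilon\le C\log d$ and $\delta\le 1/(2n)$.
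\end{assumption}

For an exponential lower bound we use the circuit form of the exponential time hypothesis, stated for sparse formulas \citep{impagliazzo2001problems}.

\begin{assumption}[Non-uniform exponential time hypothesis]\label{ass:eth}
There is a constant $c_0>0$ such that, for infinitely many $s$, no circuit of size $2^{c_0s}$ decides satisfiability on $\cF_s$.
\end{assumption}

\subsection{Leave-one-out solvers}

All three reductions produce the same kind of object.

\begin{definition}[Leave-one-out solver]\label{def:loo}
Let $\cU\subseteq\cF_s$ be a set of satisfiable formulas. An $(n,p)$ leave-one-out solver for $\cU$ is a randomized circuit with the following property. Let $\Phi=(\varphi_1,\dots,\varphi_n)$ be any list of distinct members of $\cU$ in lexicographic order. Then there is an index $i$ such that, on input
\[
\bigl(\Phi,\ i,\ (w(\varphi_j))_{j\ne i}\bigr),
\]
the circuit outputs a satisfying assignment of $\varphi_i$ with probability at least $p$.
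\end{definition}

Such a solver needs $n-1$ solved formulas as input, and may then succeed only on the easiest formula of the list. The next theorem shows that it is nonetheless as strong as an ordinary solver.

\begin{theorem}[From leave-one-out solvers to circuits]\label{thm:loo}
Let $n\ge2$. Suppose that $\cU\subseteq\cF_s$ has an $(n,p)$ leave-one-out solver of size $T$. Then a deterministic circuit of size $(T/p)\cdot(ns)^{O(1)}$ finds a satisfying assignment for every $\varphi\in\cU$.
\end{theorem}

The circuit is described in Algorithm~\ref{alg:solver}, where $L:=\ln|\cF_s|=6s\ln(2s)$. Its advice depends on $\cU$ and on the solver, but not on the input $\varphi$.

\begin{algorithm}[H]
\caption{Solving a formula with a leave-one-out solver}\label{alg:solver}
\renewcommand{\algorithmicrequire}{\textbf{Input:}}
\renewcommand{\algorithmicensure}{\textbf{Output:}}
\begin{algorithmic}[1]
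\REQUIRE A formula $\varphi$. As advice, the sets $B_0,\dots,B_m\subseteq\cU$ of Lemma~\ref{lem:cover}, with the assignment $w(\cdot)$ of each of their members.
\STATE If $\varphi$ belongs to one of the sets, return its stored assignment.
\FOR{$j=1,\dots,m$}
\STATE Sort $B_j\cup\{\varphi\}$ into a list $\Phi$, and let $i$ be the position of $\varphi$.
\STATE Run the solver $\lceil (L+1)/p\rceil$ times on $\Phi$, $i$ and the stored assignments of $B_j$.
\ENDFOR
\ENSURE Any of the resulting strings that satisfies $\varphi$.
\end{algorithmic}
\end{algorithm}

\subsection{One query and two-way marginals}

We first apply Theorem~\ref{thm:loo} to the query \eqref{eq:query}. It can be written as a CNF formula whose clauses have $\lceil\log_2 n\rceil+3$ literals.

\begin{theorem}[One query]\label{thm:one}
Fix $\alpha<1$.
\begin{enumerate}
\item[(1)] Under Assumption~\ref{ass:range}, if there is an efficient $(\varepsilon,\delta)$-DP, $\alpha$-accurate one-query synthesizer, then $\NP\subseteq\Ppoly$.
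\item[(2)] Under Assumption~\ref{ass:eth}, for every $b\ge1$ there is $c>0$ for which the following is impossible. For all large $d$, circuits of size $2^{cd}|\psi|^b$ compute an $(\varepsilon,\delta)$-DP, $\alpha$-accurate one-query synthesizer with $2\le n\le2^{cd}$, $\varepsilon\le cd$ and $\delta\le1/(2n)$.
\end{enumerate}
\end{theorem}

\begin{remark}
With unrestricted computation, $O(1/\alpha)$ records suffice at $\varepsilon=1$. One perturbs the count of $\psi$ and searches $\{0,1\}^d$ for a satisfying and a falsifying record. Part (2) says that this search is optimal up to the constant in the exponent, even if exponentially many records are available.
\end{remark}

The formula $\psi_\Phi$ grows with the dataset. The next result concerns a fixed and very simple family of queries.

\begin{theorem}[Two-way marginals]\label{thm:marginals}
There is an absolute constant $\alpha_0>0$ such that the following holds for every $\theta<1$. Suppose that Assumption~\ref{ass:range} holds with $n\le d^{\theta}$. If there is an efficient $(\varepsilon,\delta)$-DP, $\alpha_0$-accurate marginal synthesizer, then $\NP\subseteq\Ppoly$.
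\end{theorem}

\begin{remark}
The restriction on $\delta$ cannot be removed. Publishing $k$ randomly chosen rows is $(0,k/n)$-DP, and it is $\alpha$-accurate for some $k=O(\alpha^{-2}\log(2|\cQ|))$. Thus the threshold $1/(2n)$ is optimal up to a constant factor in Theorem~\ref{thm:one}, and up to a factor $O(\log d)$ in Theorem~\ref{thm:marginals}.
\end{remark}

\begin{remark}
The proofs of Theorems~\ref{thm:one}(1) and~\ref{thm:marginals} apply the privacy inequality only to events that small circuits can recognize. They therefore also cover computational differential privacy against polynomial-size distinguishers \citep{mironov2009computational}, provided that the total additive slack is at most $1/(2n)$.
\end{remark}

\subsection{Arbitrary summaries}

A synthetic dataset displays a witness openly, whereas a general summary might hide it. We show that a witness can still be extracted from the answers of the summary.

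\begin{theorem}[Summaries]\label{thm:summary}
Fix $\alpha<1/2$. Under Assumption~\ref{ass:range}, if there is an efficient $(\varepsilon,\delta)$-DP, $\alpha$-accurate one-query summarizer, then $\NP\subseteq\Ppoly$.
\end{theorem}

\begin{remark}
The summary is fixed before it sees the circuits used in the proof, and these circuits have more than $n$ gates. Theorem~\ref{thm:summary} therefore does not replace the cryptographic lower bounds for query families with short descriptions, or for explicit lists of queries \citep{ullman2013answering}.
\end{remark}

\section{Matching upper bounds}\label{sec:converse}

The assumption in our lower bounds cannot be weakened. For marginals, this follows from a known algorithm.

\begin{lemma}[DualQuery, \citealp{gaboardi2014dual}]\label{lem:dq}
Let $\cQ$ be a finite family of predicates on $\{0,1\}^d$ that is closed under negation. Let $\varepsilon\le1$. There is an $(\varepsilon,\delta)$-DP algorithm that outputs a synthetic dataset whose error, with probability at least $9/10$, is at most
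\[
\left(\frac{\sqrt d}{n\varepsilon}\right)^{1/3}\cdot\log^{O(1)}\!\left(\frac{nd|\cQ|}{\delta}\right).
\]
It runs in time polynomial in $n$, $d$ and $|\cQ|$ with two kinds of calls. It samples from explicit distributions on $\cQ$, and it asks for a record that satisfies the largest number of predicates in a given list.
\end{lemma}

\begin{theorem}[Characterization]\label{thm:equiv}
Fix $\theta\in(1/2,1)$ and $0<\alpha\le\min\{\alpha_0,1/3\}$. Let $n=\lfloor d^{\theta}\rfloor$, $\varepsilon=1$ and $\delta=n^{-2}$. The following statements are equivalent.
\begin{enumerate}
\item[(a)] $\NP\subseteq\Ppoly$.
\item[(b)] There is an efficient $(\varepsilon,\delta)$-DP, $\alpha$-accurate one-query synthesizer.
\item[(c)] There is an efficient $(\varepsilon,\delta)$-DP, $\alpha$-accurate one-query summarizer.
\item[(d)] There is an efficient $(\varepsilon,\delta)$-DP, $\alpha$-accurate marginal synthesizer.
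\end{enumerate}
Statements (a), (b) and (c) remain equivalent for every polynomially bounded $n\ge2/\alpha$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:equiv} determines the role of cryptography in these tasks. Deriving one-way functions from the hardness of any one of them is the same problem as deriving one-way functions from $\NP\not\subseteq\Ppoly$. The theorem also justifies the optimization oracle in Lemma~\ref{lem:dq}. Any efficient synthesizer with comparable sample size yields polynomial-size circuits for that oracle.
\end{remark}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that private synthesis is hard under the worst-case assumption $\NP\not\subseteq\Ppoly$, and that this assumption is necessary against circuits. The reduction never needs to generate hard instances together with their solutions, which is the step for which earlier proofs use one-way functions. It takes the solved instances as advice, and a tournament argument keeps the advice short.

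Three questions remain. First, Theorem~\ref{thm:marginals} stops just below $n=d$, because the constraints on one record must describe all $n$ formulas. Known limits on instance compression \citep{fortnow2011infeasibility} suggest that a different idea is needed for larger $n$. We do not know whether $\NP\not\subseteq\Ppoly$ implies hardness of marginal synthesis for every polynomial sample size. Second, our reduction is non-uniform, and we do not obtain hardness from $\NP\not\subseteq\mathsf{BPP}$. Third, it would be interesting to base the hardness of answering $n^{2+o(1)}$ explicitly given queries \citep{ullman2013answering} on a worst-case assumption about $\NP$.

\appendix

\section{Proof of main results}\label{app:proofs}

\subsection{Proof of Theorem~\ref{thm:loo}}

We may assume that $\cU$ is nonempty. For each $n$-element set $A\subseteq\cU$, sort $A$ and let $a(A)\in A$ be the formula at an index given by Definition~\ref{def:loo}. Apply Lemma~\ref{lem:cover} to obtain sets $B_0,\dots,B_m$ with $m\le\lceil nL\rceil$. Run Algorithm~\ref{alg:solver} with these sets, using independent coins in every call to the solver.

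Fix $\varphi\in\cU$. If $\varphi$ lies in one of the sets, the algorithm succeeds in its first step. Otherwise $a(B_j\cup\{\varphi\})=\varphi$ for some $j\ge1$. Each call in the $j$-th iteration then succeeds with probability at least $p$. All of them fail with probability at most
\[
(1-p)^{(L+1)/p}\le e^{-(L+1)}.
\]
Since $|\cU|\le e^{L}$, a union bound shows that some choice of coins works for every $\varphi\in\cU$. We fix such a choice.

The resulting deterministic circuit stores at most $(m+1)(n-1)$ solved formulas and calls the solver $m\lceil(L+1)/p\rceil$ times. The lookup, each sorting and each check of an assignment take $(ns)^{O(1)}$ gates. The total size is $(T/p)\cdot(ns)^{O(1)}$. \qed

\subsection{Proof of Theorem~\ref{thm:one}}\label{app:one}

\textbf{Step 1. The query.} Given $s$, put $d=2s$, $n=n(d)$ and $\ell=\lceil\log_2n\rceil$. For large $s$ we have $\ell\le s$. In part (1) this follows from Assumption~\ref{ass:range}, and in part (2) it holds when $c\le1/4$.

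For $u\in\{0,1\}^\ell$ with binary value $k$, let $\iota(u)=\min\{k+1,n\}$. For $i\in[n]$, let $u_i$ be the string with value $i-1$, so that $\iota(u_i)=i$. For a list $\Phi\in\cF_s^n$ and $(u,w)\in\{0,1\}^{\ell}\times\{0,1\}^s$, define
\begin{equation}\label{eq:psi}
\psi_\Phi(u,w):=\varphi_{\iota(u)}(w)=\bigwedge_{u'\in\{0,1\}^\ell}\ \bigwedge_{D\in\varphi_{\iota(u')}}\bigl(u\ne u'\ \vee\ D(w)\bigr),
\end{equation}
where $D$ ranges over clauses. The condition $u\ne u'$ is a disjunction of $\ell$ literals. Hence $\psi_\Phi$ is a CNF formula with at most $4ns$ clauses. We regard it as a formula on $d$ bits that ignores the last $d-\ell-s$ of them.

\textbf{Step 2. The solver.} Let $\cU$ be the set of all satisfiable formulas in $\cF_s$, and let $\Phi$ be a list of members of $\cU$. Let $\bX_\Phi$ be the dataset whose $j$-th row is $(u_j,w(\varphi_j))$, padded with zeros. Let $\cM$ be the synthesizer with public input $\psi_\Phi$. Define $E_i$ as the set of outputs having a row whose $w$-part satisfies $\varphi_i$.

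We have $\psi_\Phi(\bX_\Phi)=1$ and $\alpha<1$. So an accurate output has a row that satisfies $\psi_\Phi$, and it lies in $E_1\cup\dots\cup E_n$. By Lemma~\ref{lem:erase}, there is an index $i$ with
\begin{equation}\label{eq:p}
\PP\{\cM(\bX_\Phi^{(i)})\in E_i\}\ge p:=\frac{e^{-\varepsilon}}{6n}.
\end{equation}
The dataset $\bX_\Phi^{(i)}$ can be formed from $i$ and $(w(\varphi_j))_{j\ne i}$. Our solver forms it, runs $\cM$, and scans the output for an assignment that satisfies $\varphi_i$. By \eqref{eq:p}, this is an $(n,p)$ leave-one-out solver for $\cU$.

\textbf{Step 3. The size.} If $\cM$ has size $T$, its output has at most $T$ rows, so the solver has size $T\cdot(ns)^{O(1)}$. By Theorem~\ref{thm:loo}, a circuit of size
\begin{equation}\label{eq:size}
e^{\varepsilon}\,T\cdot(ns)^{O(1)}
\end{equation}
solves every satisfiable formula in $\cF_s$. Checking its output decides satisfiability.

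In part (1), the bound \eqref{eq:size} is polynomial in $s$, so $\NP\subseteq\Ppoly$. In part (2), we have $|\psi_\Phi|\le n\,s^{O(1)}$, so \eqref{eq:size} is at most $2^{O(bcs)}s^{O(b)}$. For sufficiently small $c$, this is below $2^{c_0s}$ for all large $s$, contrary to Assumption~\ref{ass:eth}. \qed

\subsection{Proof of Theorem~\ref{thm:marginals}}

Let $t,\kappa$ and $\rho$ be the constants of Lemmas~\ref{lem:pcp} and~\ref{lem:code}, and set
\[
\alpha_0:=\frac{\kappa\rho}{2^t(t+1)}.
\]
Given $s$, put $d=s^{A}$ and $n=n(d)$, where the integer $A$ is chosen in Step 2. For large $s$ we have $\ell=\lceil\log_2n\rceil\le s$. Let $\cU$ be the set of satisfiable formulas in $\cF_s$, let $\Phi$ be a list of $n$ members of $\cU$, and let $\psi_\Phi$ be as in \eqref{eq:psi}.

\textbf{Step 1. Local constraints.} Apply the code of Lemma~\ref{lem:code} to strings of length $\ell+s$. Let $C_\Phi$ be the circuit that, on input $z$, computes $(u,w)=\mathrm{Dec}(z)$ and accepts if and only if $\mathrm{Enc}(u,w)=z$ and $\psi_\Phi(u,w)=1$. Thus $C_\Phi$ accepts exactly the encodings of the pairs that satisfy $\psi_\Phi$. Its size is at most $n\,s^{O(1)}$.

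Lemma~\ref{lem:pcp} gives a list of $J$ constraints on $(z,y)$. Write $b_{j,1},\dots,b_{j,t_j}$ for the bits read by the $j$-th constraint, where $t_j\le t$. Let $P_j\subseteq\{0,1\}^{t_j}$ be the set of patterns that satisfy it.

\textbf{Step 2. The records.} A record consists of $z$, then $y$, then one further bit $v_{j,a}$ for each $j\in[J]$ and $a\in P_j$. Since $\log n\le s$, the number of these bits is at most $n\,s^{c_1}$ for an absolute constant $c_1$ and all large $s$. Choose $A\ge c_1/(1-\theta)$. Then
\[
n\,s^{c_1}\le d^{\theta}d^{1-\theta}=d,
\]
so the record can be padded with zeros to length $d$.

The $k$-th row of the dataset $\bX_\Phi$ has $z=\mathrm{Enc}(u_k,w(\varphi_k))$. Its $y$ is the string from Lemma~\ref{lem:pcp}(1), and $v_{j,a}=\mathbf 1_{\{(b_{j,1},\dots,b_{j,t_j})=a\}}$. This row is computable in time $d^{O(1)}$ from $\Phi$, $k$ and $w(\varphi_k)$.

\textbf{Step 3. Marginals test the constraints.} For an arbitrary record $\mathbf x\in\{0,1\}^d$, define
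\[
g_j(\mathbf x):=\sum_{a\in P_j}v_{j,a}\Bigl(1-\sum_{h=1}^{t_j}\mathbf 1_{\{b_{j,h}\ne a_h\}}\Bigr).
\]
The term indexed by $a$ is at most $1$ if $a$ equals the pattern $(b_{j,1},\dots,b_{j,t_j})$, and at most $0$ otherwise. Therefore
\begin{equation}\label{eq:gj}
g_j(\mathbf x)\le\mathbf 1_{\{\mathbf x\text{ satisfies constraint }j\}}.
\end{equation}
On every row of $\bX_\Phi$ we have $g_j=1$. Also, $g_j$ is a sum of at most $2^t(t+1)$ conjunctions of one or two literals, with coefficients $\pm1$. Hence every $\alpha_0$-accurate output $\bY$ satisfies
\[
g_j(\bY)\ge 1-2^t(t+1)\alpha_0=1-\kappa\rho,\qquad j\in[J].
\]
Average this inequality over $j$ and use \eqref{eq:gj}. It follows that some row of $\bY$ violates at most a fraction $\kappa\rho$ of the constraints. By Lemma~\ref{lem:pcp}(2), the $z$-part of this row is within distance $\rho$ of a string accepted by $C_\Phi$. By Lemma~\ref{lem:code}, it decodes to a pair $(u,w)$ with $\varphi_{\iota(u)}(w)=1$.

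\textbf{Step 4. The solver.} Let $E_i$ be the set of outputs having a row whose $z$-part decodes to a pair $(u,w)$ with $\varphi_i(w)=1$. By Step 3, the synthesizer $\cM$ satisfies $\PP\{\cM(\bX_\Phi)\in\bigcup_iE_i\}\ge2/3$. Lemma~\ref{lem:erase} gives an index $i$ for which \eqref{eq:p} holds.

By Step 2, the dataset $\bX_\Phi^{(i)}$ is computable in time $d^{O(1)}$ from $\Phi$, $i$ and $(w(\varphi_j))_{j\ne i}$. Running $\cM$ on it and decoding every row of the output gives an $(n,p)$ leave-one-out solver for $\cU$ of size $d^{O(1)}$. The quantities $d$, $n$ and $1/p$ are all polynomial in $s$. Theorem~\ref{thm:loo} now gives $\NP\subseteq\Ppoly$. \qed

\subsection{Proof of Theorem~\ref{thm:summary}}

Let $\cU$ be the set of formulas in $\cF_s$ with exactly one satisfying assignment. Let $\Phi$ be a list of $n$ members of $\cU$. Take $d=2s$, $\psi_\Phi$ and $\bX_\Phi$ as in Appendix~\ref{app:one}.

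\textbf{Step 1. Hybrid queries.} For $\mathbf r=(r_1,\dots,r_n)\in(\{0,1\}^s)^n$ and $\mathbf m\in\{0,1\}^n$, consider
\[
q_{\mathbf r,\mathbf m}(u,w):=\psi_\Phi(u,w)\wedge\bigl(\langle r_{\iota(u)},w\rangle\oplus m_{\iota(u)}\bigr).
\]
A circuit for it is computable in polynomial time from $(\Phi,\mathbf r,\mathbf m)$. Let $\sigma=(ns)^{O(1)}$ bound the size of these circuits, and let $\cM$ be the summarizer with public inputs $\psi_\Phi$ and $\sigma$.

For $0\le k\le n$, define a distribution $H_k$ on these circuits by drawing $\mathbf r$ uniformly and setting
\[
m_j=\langle r_j,w(\varphi_j)\rangle\oplus\mathbf 1_{\{j\le k\}},\qquad j\in[n].
\]
If $\psi_\Phi(u,w)=1$, then $w=w(\varphi_{\iota(u)})$ by uniqueness. So every circuit drawn from $H_0$ computes the constant $0$, and every circuit drawn from $H_n$ computes $\psi_\Phi$.

For an output $S$ of $\cM$, let
\[
\pi_k(S):=\PP_{q\sim H_k}\{S(q)>1/2\},
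\]
where a malformed output is read as the zero function. Since $\psi_\Phi(\bX_\Phi)=1$ and $\alpha<1/2$, an accurate summary of $\bX_\Phi$ has $\pi_0(S)=0$ and $\pi_n(S)=1$. It therefore belongs to one of the sets
\[
E_i:=\{S:\pi_i(S)-\pi_{i-1}(S)\ge1/n\},\qquad i\in[n].
\]
By Lemma~\ref{lem:erase}, there is an index $i$ for which \eqref{eq:p} holds.

\textbf{Step 2. Extraction.} Suppose that we know $S\in E_i$ and $(w(\varphi_j))_{j\ne i}$. Define a randomized procedure $g$ on input $r\in\{0,1\}^s$ as follows.
\begin{enumerate}
\item[(1)] Set $r_i=r$, and draw $m_i$ uniformly.
\item[(2)] For $j\ne i$, draw $r_j$ uniformly and set $m_j=\langle r_j,w(\varphi_j)\rangle\oplus\mathbf 1_{\{j<i\}}$.
\item[(3)] Return $m_i\oplus1$ if $S(q_{\mathbf r,\mathbf m})>1/2$, and return $m_i$ otherwise.
\end{enumerate}
Let $r$ be uniform and write $\xi=\langle r,w(\varphi_i)\rangle$. The bit $m_i\oplus\xi$ is uniform and independent of $\mathbf r$. If it equals $1$, the query has law $H_i$, and $g(r)=\xi$ with probability $\pi_i(S)$. If it equals $0$, the query has law $H_{i-1}$, and $g(r)=\xi$ with probability $1-\pi_{i-1}(S)$. Consequently,
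\[
\PP\{g(r)=\langle r,w(\varphi_i)\rangle\}=\frac12+\frac{\pi_i(S)-\pi_{i-1}(S)}2\ge\frac12+\frac1{2n}.
\]
By Lemma~\ref{lem:gl}, we can list $w(\varphi_i)$ with probability at least $1/2$, using $(ns)^{O(1)}$ evaluations of $S$. We recognize it by evaluating $\varphi_i$.

\textbf{Step 3. The solver.} Run $\cM$ on $\bX_\Phi^{(i)}$ and apply Step 2 to its output. This is an $(n,p/2)$ leave-one-out solver for $\cU$ of polynomial size. Theorem~\ref{thm:loo} gives polynomial-size circuits that solve every formula in $\cU$, and Lemma~\ref{lem:vv} gives $\NP\subseteq\Ppoly$. \qed

\subsection{Proof of Theorem~\ref{thm:equiv}}

For large $d$, the chosen parameters satisfy Assumption~\ref{ass:range}. So each of (b), (c) and (d) implies (a), by Theorems~\ref{thm:one}, \ref{thm:summary} and~\ref{thm:marginals} respectively. Now assume (a).

\textbf{Statements (b) and (c).} Let $n\ge2/\alpha$ be polynomially bounded. Let $G$ and $G'$ be independent, with $\PP(G=k)=\PP(G'=k)=2^{-k-1}$ for $k\ge0$. Then $Z=G-G'$ satisfies $\PP(Z=z)=2^{-|z|}/3$. The count $n\,\psi(\bX)$ changes by at most one between neighbors, so $n\,\psi(\bX)+Z$ is $(\ln2,0)$-DP.

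To use finitely many coins, cap $G$ and $G'$ at $K=\lceil\log_2(6n^2)\rceil$. This changes the law of $Z$ by at most $2^{1-K}$ in total variation. The capped mechanism is therefore $(\ln2,\delta')$-DP with $\delta'=3\cdot2^{1-K}\le n^{-2}$. Moreover, $|Z|\le\max\{G,G'\}\le2$ with probability at least $3/4$.

Let $k$ be the noisy count, clipped to $\{0,\dots,n\}$. By (a), polynomial-size circuits find a record that satisfies $\psi$ and a record that does not, whenever these exist. If only one of them exists, then $\psi$ is constant and we output any record. Otherwise we output $k$ copies of the first and $n-k$ copies of the second. This step uses only $\psi$ and $k$, so it preserves privacy. The error is at most $2/n\le\alpha$ with probability at least $3/4$, which proves (b). The circuit $q\mapsto q(\bY)$ is then an accurate summary, which proves (c).

\textbf{Statement (d).} Apply Lemma~\ref{lem:dq} to the $O(d^2)$ marginals and their negations, with privacy parameters $1$ and $n^{-2}/2$. Its error is at most $d^{-(\theta-1/2)/3}\log^{O(1)}d$, which is below $\alpha$ for large $d$. By (a), each optimization call can be answered exactly by a circuit of polynomial size.

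Each of the polynomially many sampling calls can be implemented with $d^{O(1)}$ fair coins, up to total variation error $2^{-d}$. The law of the output thus changes by at most $\eta=d^{O(1)}2^{-d}$. This adds at most $(1+e)\eta\le n^{-2}/2$ to $\delta$, and it leaves the success probability above $2/3$ for large $d$. This proves (d). \qed

\section{Technical lemmas}\label{app:lemmas}

The first lemma is the only place where the lower bounds use privacy.

\begin{lemma}[Erasing one record]\label{lem:erase}
Let $\cM$ be $(\varepsilon,\delta)$-DP on datasets of $n$ rows, with $\delta\le1/(2n)$. Let $\bX$ be a dataset, and let $E_1,\dots,E_n$ be sets of outputs with $\PP\{\cM(\bX)\in\bigcup_iE_i\}\ge2/3$. Then, for some $i\in[n]$,
\[
\PP\{\cM(\bX^{(i)})\in E_i\}\ge\frac{e^{-\varepsilon}}{6n}.
\]
\end{lemma}

\begin{proof}
By the union bound, $\PP\{\cM(\bX)\in E_i\}\ge2/(3n)$ for some $i$. The datasets $\bX$ and $\bX^{(i)}$ are neighbors, so
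\[
\PP\{\cM(\bX^{(i)})\in E_i\}\ge e^{-\varepsilon}\left(\frac{2}{3n}-\delta\right)\ge\frac{e^{-\varepsilon}}{6n}.\qedhere
\]
\end{proof}

The second is a form of the dominating-set argument of \citet{ko1983self} and \citet{amir2003some}.

\begin{lemma}[Small dominating families]\label{lem:cover}
Let $\cU$ be a nonempty finite set and $n\ge2$. Suppose that an element $a(A)\in A$ is chosen for each $n$-element set $A\subseteq\cU$. Then there are $m\le\lceil n\ln|\cU|\rceil$ and sets $B_0,\dots,B_m\subseteq\cU$, with $|B_0|\le n-1$ and $|B_j|=n-1$ for $j\ge1$, such that the following holds. Every $u\in\cU$ outside these sets satisfies $a(B_j\cup\{u\})=u$ for some $j\ge1$.
\end{lemma}

\begin{proof}
Start with $R=\cU$, and repeat the following step while $r:=|R|\ge n$. The map $A\mapsto A\setminus\{a(A)\}$ sends the $n$-element subsets of $R$ to its $(n-1)$-element subsets. Hence some set $B$ has at least
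\[
\binom rn\Big/\binom r{n-1}=\frac{r-n+1}{n}
\]
preimages. Each preimage has the form $B\cup\{u\}$ with $u\in R\setminus B$ and $a(B\cup\{u\})=u$. Record $B$, and delete from $R$ the members of $B$ and all these elements $u$. The number of deleted elements is at least
\[
\frac{r-n+1}{n}+n-1\ge\frac rn .
\]
After $k$ steps we have $|R|\le e^{-k/n}|\cU|$. So the process stops after at most $\lceil n\ln|\cU|\rceil$ steps. Let $B_1,\dots,B_m$ be the recorded sets, and let $B_0$ be the final set $R$.
\end{proof}

\end{document}
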